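# Out(Fₙ) has locally uniform exponential growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$ there is a constant $N(n)$ with the following property. If a subset of $\mathrm{Out}(F_n)$ generates a group that is not virtually abelian, then two words of length at most $N(n)$ in that subset freely generate a free semigroup. Hence the growth rates of all finitely generated subgroups of $\mathrm{Out}(F_n)$ and $\mathrm{Aut}(F_n)$ that are not virtually abelian are bounded away from 1.

## 1. Introduction

Let $S$ be a finite generating set of a group $H$, and let $B_S(r)$ be the ball of radius $r$. The growth rate is $\omega(H,S)=\lim |B_S(r)|^{1/r}$. The group $H$ has *uniform exponential growth* if $\inf_S\omega(H,S)>1$. A group has *locally uniform exponential growth* if one lower bound greater than 1 serves for all its finitely generated subgroups of exponential growth. Call two elements a *free pair* if they freely generate a free semigroup.

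**Theorem A.** *For every $n$ there is $N=N(n)$ such that, for every $S\subset \mathrm{Out}(F_n)$, either $\langle S\rangle$ is virtually abelian or $B_S(N)$ contains a free pair.*

A free pair in $B_S(N)$ gives $|B_S(rN)|\ge 2^r$. Since $\mathrm{Aut}(F_n)$ embeds in $\mathrm{Out}(F_{n+1})$, we obtain the following.

**Corollary B.** *There is $\varepsilon(n)>0$ such that $\omega(H,S)\ge 1+\varepsilon(n)$ for every finitely generated subgroup $H$ of $\mathrm{Out}(F_n)$ or $\mathrm{Aut}(F_n)$ that is not virtually abelian, and for every finite generating set $S$ of $H$.*

### Previous results

Mangahas [Ma] proved the corresponding theorem for mapping class groups, using Fujiwara's uniform ping-pong. Clay and Pettet [CP] raised the problem of extending it to $\mathrm{Out}(F_n)$, and Ng [Ng] lists that problem as open. The following cases were known.

- The whole groups $\mathrm{Out}(F_n)$ and $\mathrm{Aut}(F_n)$ have uniform exponential growth, because they map onto $\mathrm{GL}_n(\mathbb Z)$ [AAS, EMO]. Breuillard's theorem [Br] gives a uniform bound for subgroups whose image in $\mathrm{GL}_n(\mathbb Z)$ is not virtually solvable.
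- Bering [Be] treated linearly growing subgroups.
- Kropholler, Lyman and Ng [KLN] treated extensions with hyperbolic kernel, including $\mathrm{Aut}(F_2)$.

To my knowledge, for $n\ge3$ it was not known that every finitely generated subgroup of exponential growth has uniform exponential growth, even with a bound depending on the subgroup. The results on hierarchically hyperbolic groups [ANS] do not apply to $\mathrm{Out}(F_n)$, and acylindrical hyperbolicity alone does not imply uniform exponential growth [AH].

Theorem A covers all subgroups in all ranks. It produces free semigroups. I do not claim uniformly short free subgroups.

### Method

The proof shares one step with Fujiwara's argument [Fu] for uniform exponents, and loosely resembles it in a second.

The first is that a uniform lower bound on translation length makes ping-pong uniform. In §3 this handles exponentially growing automorphisms.

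The second concerns elements that act at very different scales. Instead of taking a large power of the smaller element, one studies the conjugates of one element by powers of the other. If these are trapped in a small set, acylindricity and the pigeonhole principle force an algebraic conclusion.

Polynomially growing automorphisms have translation length zero on the free factor and free splitting complexes, so for them we measure scale by the derived series of $F_n$. In §4 we find short elements $b,w$ with $w$ lying deeper than $b$. If $b,wb$ is not a free pair, the conjugates $b^jwb^{-j}$ generate a finitely generated group. The main new result, Theorem 5.4, then takes the place of acylindricity. In §6 it forces $w$ to preserve the noncyclic vertex groups of a splitting attached to $b$. An induction in §7 finishes the proof.

The cited results are stated where they are used. Two of them are quoted from arXiv preprints: unique roots in (F2), and the translation bound (E2).

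## 2. Preliminaries

Write $F=F_n$, with $n\ge2$. Its derived series is $F^{(k)}$, with $F^{(0)}=F$, and its lower central series is $\gamma_mF$. Write $\mathrm{ad}(g)$ for $x\mapsto gxg^{-1}$. A *bounded* word length or exponent is one bounded in terms of $n$ alone. Any lift of a free pair through a homomorphism is a free pair.

Let $\mathrm{IA}_n(3)$ be the kernel of $\mathrm{Out}(F)\to \mathrm{GL}_n(\mathbb Z/3)$. We use the following facts.

**(F1)** Virtually solvable subgroups of $\mathrm{Out}(F)$ are virtually abelian. Abelian subgroups are finitely generated, of rank at most $2n-3$ [BFH3, CV].

**(F2)** In $\mathrm{IA}_n(3)$, $x^m=y^m$ with $m\ne0$ implies $x=y$ [Gu]. Thus this group is torsion-free, and elements with commuting nonzero powers commute. Each of its elements fixes every periodic conjugacy class of free factors [HM1, Theorem II.3.1].

**(F3)** An element of $\mathrm{Out}(F)$ that is trivial in $\mathrm{Out}(F/\gamma_mF)$ for all $m$ is trivial [BL].

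**(F4)** Every polynomially growing element of $\mathrm{IA}_n(3)$ is represented by a map $f$ of a finite connected graph with oriented edges $E_1,\dots,E_r$, such that $f$ fixes the vertices and $f(E_i)=E_iu_i$. Here $u_i$ is a closed, possibly trivial, path in $E_1\cup\dots\cup E_{i-1}$ [BFH1, §5.7; BFH2]. We call an outer automorphism with such a representative *UPG*. It acts unipotently on $H_1(F)$.

By (F1) and (F2), two noncommuting elements of $\mathrm{IA}_n(3)$ generate a group that is not virtually solvable.

The first lemma is Milnor's argument [Mi].

**Lemma 2.1.** *If $b,wb$ is not a free pair, then $\langle b^jwb^{-j}:j\in\mathbb Z\rangle$ is finitely generated.*

*Proof.* Take distinct positive words $u,v$ in $b,wb$ with the same value, and cancel their common prefix. If both are still nonempty, replace them by $uv,vu$. If $v$ is empty, replace them by $ux,xu$, where the letter $x$ differs from the first letter of $u$. We obtain distinct words of equal length and equal value.

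Put $w_j=b^jwb^{-j}$. The relation becomes
$$w_0^{\epsilon_0}\cdots w_l^{\epsilon_l}=w_0^{\delta_0}\cdots w_l^{\delta_l},\qquad \epsilon_i,\delta_i\in\{0,1\}.$$
After cancelling and conjugating, $\epsilon_0\ne\delta_0$ and $\epsilon_l\neq\delta_l$. If $l=0$ then $w=1$. Otherwise $w_l\in\langle w_0,\dots,w_{l-1}\rangle$ and $w_0\in\langle w_1,\dots,w_l\rangle$. So $b$ normalizes $\langle w_0,\dots,w_{l-1}\rangle$. ∎

**Lemma 2.2.** *Let $a,a'\in \mathrm{IA}_n(3)$ be noncommuting, and put $H=\langle a,a'\rangle$. Then $[H,H]$ contains two noncommuting words of bounded length in $a,a'$.*

*Proof.* Put $z=[a,a']$. Let $A_k$ be generated by the conjugates of $z$ by words of length at most $k$. It suffices to show that $A_{2n}$ is nonabelian.

Suppose it is abelian. By (F1), $A_k$ and $A_{k+1}$ have the same rank for some $k<2n$. The conjugates of $A_k$ by the generators lie in $A_{k+1}$, so $H$ commensurates $A_k$. Thus every $H$-conjugate of $z$ has a nonzero power in $A_k$. By (F2) these conjugates all commute. So $H$ is metabelian, a contradiction. ∎

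**Lemma 2.3.** *A UPG element has a representative $W$ of one of the following types.*

- *(I) $F=A_1*A_2$, where the $A_i$ are nontrivial and $W$-invariant.*
- *(II) $F=A*\langle t\rangle$, where $W(A)=A$ and $W(t)=tv$ with $v\in A$.*

*The restrictions to $A_1,A_2$, or to $A$, are UPG.*

*Proof.* Remove the top edge $E$ of the graph in (F4). Each remaining component is $f$-invariant. If $E$ separates and one side is contractible, pass to the other side and repeat. Otherwise take the automorphism induced by $f$ at the initial vertex of $E$. It has type (I) if $E$ separates and type (II) if not. ∎

We say that $b$ is *trivial on* a free factor system if each factor is fixed pointwise by some representative of $b$.

**Lemma 2.4.** *Let $b\ne1$ be UPG. Suppose that a free factor system $\mathcal F$ carries every noncyclic subgroup of the form $\mathrm{Fix}(W)$, where $W$ represents $b$. Then $b$ is not trivial on $\mathcal F$.*

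*Proof.* We first find distinct representatives $W,W'$ whose fixed subgroups are noncyclic and intersect nontrivially. By Lemma 2.3 and induction on rank, we may assume that the restrictions to the factors are inner.

In type (I), write $W|A_i=\mathrm{ad}(a_i)$ with $a_i\in A_i$, taking $a_i=1$ if $A_i$ is cyclic. We may assume $a_1\ne1$, so $A_1$ is noncyclic. Then $W$ fixes $a_1$ and the centralizer of $a_2$ in $A_2$. The representative $W'=\mathrm{ad}(a_1)^{-1}W$ fixes $A_1$.

In type (II), normalize so that $W|A=\mathrm{id}$ and $W(t)=utv$, where $u,v\in A$ and $u=1$ if $A$ is cyclic. Replacing $t$ by $t^{-1}$ if necessary, assume $v\neq1$. Then $W$ fixes $A$, and it also fixes $tvt^{-1}$ if $A$ is cyclic. The representative $W'=\mathrm{ad}(v)W$ fixes $v$, and it fixes $t^{-1}at$ for every $a\in A$ commuting with $u$.

The two fixed subgroups intersect nontrivially, so they lie in the same conjugate $C$ of a factor of $\mathcal F$. Representatives of $b$ that agree on a noncyclic subgroup are equal. A representative fixing $C$ pointwise would therefore equal both $W$ and $W'$. ∎

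## 3. Exponentially growing elements

For a free group $A$ of rank at least 2, let $\mathcal{FS}(A)$ be its free splitting complex. It is hyperbolic [HM2]. We use the following results.

**(E1)** An exponentially growing $\phi$ has an attracting lamination $\Lambda$. Its free factor support is a single class $[A]$ of rank at least 2. There is a homomorphism $\mathrm{Stab}(\Lambda)\to\mathbb Z$ that is nonzero on each element having $\Lambda$ as an attracting lamination [BFH1, §3 and Corollary 3.3.1].

**(E2)** An element of $\mathrm{Out}(A)$ with a filling attracting lamination has stable translation length at least $\tau$ on $\mathcal{FS}(A)$. Here $\tau>0$ depends only on the rank [HM4, Theorem A].

**(E3)** Fixed points of loxodromic elements in $\partial\mathcal{FS}(A)$ correspond bijectively and equivariantly to their filling attracting and repelling laminations [HM3, Theorem 1.2].

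**(E4)** Let $g,h$ be isometries of a $\delta$-hyperbolic space, with stable translation lengths greater than $10000\delta$ and with different fixed point sets at infinity. Then $g^{\pm1},h^{\pm1}$ is a free pair for some choice of signs [BrF, Proposition 11.1].

**(E5)** For $n\geq3$, the conjugacy classes of proper free factors have a finite equivariant colouring with the following properties [BeF, Main Theorem]. For distinct $A,B$ of one colour, there is an equivariantly defined projection $\pi_A(B)\subset\mathcal{FS}(A)$ of diameter at most $D=D(n)$. Put $d_A(B,C)=\operatorname{diam}(\pi_A(B)\cup\pi_A(C))$. For distinct $A,B,C$ of one colour,
$$\min\{d_A(B,C),\,d_B(A,C)\}\le D.$$

Let $\Gamma\le\mathrm{IA}_n(3)$ be the finite-index subgroup preserving each colour. For $n=2$, put $\Gamma=\mathrm{IA}_2(3)$.

**Proposition 3.1.** *There is $p=p(n)$ with the following property. Let $H=\langle S\rangle\le\Gamma$, and let $\phi\in H^{(2)}$ be exponentially growing. Then $\phi^{\pm p},\ s\phi^{\pm p}s^{-1}$ is a free pair for some $s\in S$ and some choice of signs.*

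*Proof.* Take $\Lambda$ and $A$ as in (E1). By (F2), $\phi$ fixes $[A]$. The restriction $\phi|A$ has $\Lambda$ as a filling attracting lamination. Choose $\tau$ in (E2) valid for all ranks at most $n$.

Suppose first that $H$ fixes $[A]$, and restrict to $\mathrm{Out}(A)$. If $H$ preserved the pair of fixed points of $\phi$ at infinity, then $[H,H]$ would fix $\Lambda$ by (E3). The homomorphism of (E1) would then vanish on $H^{(2)}$, which contains $\phi$. This is impossible. So some $s\in S$ moves that pair, and (E2) and (E4) give the conclusion.

Suppose instead that $B=sA\neq A$ as conjugacy classes, for some $s\in S$. We play ping-pong with projections, as in [Ma]. Among the other classes of the same colour, let
$$X_A=\{C:d_A(B,C)>D\},\qquad X_B=\{C:d_B(A,C)>D\}.$$
These sets are disjoint. Let $C\in X_B\cup\{B\}$ and $|k|>2D/\tau$. Then
$$d_A(B,\phi^kC)\ge d_A(B,\phi^kB)-d_A(B,C)\ge |k|\tau-D>D,$$
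so $\phi^kC\in X_A$. Symmetrically, $s\phi^ks^{-1}$ maps $X_A\cup\{A\}$ into $X_B$. Hence $\phi^p$ and $s\phi^ps^{-1}$ freely generate a free group when $p>2D/\tau$. ∎

## 4. Separating scales

The next lemma is a finite version of a known fact about unipotent groups; compare [Mo]. Its constants do not depend on the dimension.

**Lemma 4.1.** *For every $d$ there are $L$ and $c$ with the following property. Let $V$ be any $\mathbb Q$-vector space, and let $x,y\in\mathrm{GL}(V)$. If $(g-1)^d=0$ for every word $g$ of length at most $L$ in $x,y$, then $\langle x,y\rangle$ is nilpotent of class at most $c$.*

*Proof.* First regard $x,y$ as a basis of $F_2$. Let $I\subset\mathbb Q[F_2]$ be the ideal generated by all $(g-1)^d$ with $g\in F_2$. Put $\mathcal A=\mathbb Q[F_2]/I$. This algebra is generated by $X=\log x$ and $Y=\log y$.

The substitution $x\mapsto x^2,\ y\mapsto y^2$ preserves $I$. It multiplies a monomial of degree $i$ in $X,Y$ by $2^i$. Hence $\mathcal A$ is graded by degree.

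Let $\mathfrak g$ be the Lie algebra generated by $X,Y$. In each finite-dimensional quotient $\mathcal A/\mathcal A_{>m}$, the group $\langle x,y\rangle$ is Zariski dense in the exponential of the image of $\mathfrak g$. So for every $Z\in\mathfrak g$ we have $(e^Z-1)^d=0$ in that quotient, and hence $Z^d=0$ there. Since $m$ is arbitrary, $Z^d=0$ in $\mathcal A$.

It follows that $(\operatorname{ad}Z)^{2d-1}=0$ for all $Z\in\mathfrak g$. A Lie algebra in characteristic zero satisfying an Engel identity is nilpotent (Kostrikin, Zelmanov [Ze]). So $\mathfrak g$ is finite-dimensional, with basis $Z_1,\dots,Z_r$. By the Poincaré–Birkhoff–Witt theorem, $\mathcal A$ is spanned by the products $Z_1^{a_1}\cdots Z_r^{a_r}$ with all $a_i<d$. Thus $\mathcal A_{\ge c}=0$ for some $c$.

The $2^c$ products of $c$ factors from $\{x-1,y-1\}$ therefore lie in $I$. They lie in the ideal generated by finitely many of the elements $(g-1)^d$. Let $L\geq1$ bound the lengths of these $g$. Under the hypothesis, all these products vanish on $V$. So $\langle x,y\rangle$ acts trivially on the quotients of a filtration of $V$ of length $c$, and is nilpotent of class at most $c$. ∎

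For $k\ge1$ put $M_k=F^{(k)}\cap\gamma_3F$. Thus $M_1=\gamma_3F$, and $M_k=F^{(k)}$ for $k\ge2$. In both cases $F^{(k)}/M_k$ is central in $F/M_k$.

**Lemma 4.2.** *Let $k\ge1$ and $R=F^{(k)}$. Suppose that $W\in\mathrm{Aut}(F)$ represents a UPG element and acts trivially on $F/M_k$. Then $(W-1)^{2n}=0$ on $R/[R,R]$.*

*Proof.* We first record a standard fact:

$(*)$ If $y$ commutes modulo $M_k$ with a basis element $x$, then $y\in\langle x\rangle R$.

For $k=1$ this follows from $\gamma_2F/\gamma_3F=\bigwedge^2H_1(F)$. For $k\ge2$, take Fox derivatives with values in $\mathbb Z[F/F^{(k-1)}]$. They are well defined on $F/R$. For a basis element $z\ne x$, commutation gives $(1-x)\,\partial y/\partial z=0$, so $\partial y/\partial z=0$. Thus $y-1=(\partial y/\partial x)(x-1)$, which implies $y\in\langle x\rangle F^{(k-1)}$. After multiplying $y$ by a power of $x$, all its derivatives vanish. Magnus's theorem then gives $y\in R$, which proves $(*)$.

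We now induct on rank, the case of rank one being trivial. Let $W_0=\mathrm{ad}(g)W$ be the representative given by Lemma 2.3. We claim that $g\in R$.

Let $A$ be one of the $W_0$-invariant factors, $x$ a basis element of $A$, and $\rho:F\to A$ the retraction killing the other factor. Modulo $M_k$,
$$gxg^{-1}\equiv W_0(x)=\rho(W_0(x))\equiv\rho(g)\,x\,\rho(g)^{-1}.$$
By $(*)$, $g\in AR$.

In type (I) this gives $g\in A_1R\cap A_2R=R$. In type (II), write $g\in aR$ with $a\in A$. Then $ata^{-1}\equiv tv$ modulo $M_k$, and applying $\rho$ gives $v\in M_k$. By $(*)$, $a\in A\cap\langle t\rangle R\subset R$. This proves the claim.

So $W_0$ is trivial on $F/M_k$ and agrees with $W$ on $R/[R,R]$. Let $J$ be its Fox Jacobian over $\mathbb Z[F/R]$. It acts on the 1-chains of the Cayley graph of $F/R$. The cycles form the module $R/[R,R]$, on which $J$ acts as $W_0$. The map $J-1$ sends all chains to cycles.

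For an invariant factor $A$ of rank $r<n$, we have $M_k\cap A=A^{(k)}\cap\gamma_3A$, because $A$ is a retract. The induction hypothesis and the preceding paragraph, applied to $A$, show that the Jacobian $J_A$ of $W_0|A$ satisfies $(J_A-1)^{2r+1}=0$. In type (I), $J$ is block diagonal with blocks $J_{A_1},J_{A_2}$. In type (II), it is block triangular with diagonal blocks $J_A$ and $1$. In both cases $(J-1)^{2n}=0$. ∎

Feighn and Handel show that a fixed power, depending only on $n$, of every outer automorphism is *rotationless* [FH, Lemma 4.42]. We use this property only to obtain the train track representative in §6.

**Proposition 4.3.** *There is $L_1=L_1(n)$ with the following property. Let $a,a'\in\mathrm{IA}_n(3)$ be noncommuting, and suppose that all words of length at most $L_1$ in them are polynomially growing. Then there are words $b,w_1,w_2$ of length at most $L_1$, and a subgroup $R=F^{(l)}$ with $l\ge2$, such that:*

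1. *$b$ is rotationless and has nontrivial image in $\mathrm{Out}(F/R)$;*
2. *$w_1,w_2$ do not commute, and they have representatives acting trivially on $F/[R,R]$.*

*Proof.* Put $D_0=\mathrm{IA}_n(3)$. For $k\geq1$, let $D_k$ be the kernel of $\mathrm{Out}(F)\to\mathrm{Out}(F/M_k)$. Take $L,c$ from Lemma 4.1 with $d=2n$.

*Claim.* If $x,y\in D_k$ and all words of length at most $L$ in $x,y$ are polynomially growing, then $\langle x,y\rangle^{(c+1)}\le D_{k+1}$.

For $k\ge1$, choose lifts of $x,y$ acting trivially on $F/M_k$. For $k=0$, choose any lifts. Apply Lemma 4.1 to their action on the free abelian group $F^{(k)}/F^{(k+1)}$, tensored with $\mathbb Q$. The hypothesis holds by Lemma 4.2 for $k\geq1$, and by (F4) for $k=0$.

So the $c$-th derived subgroup of the lifted group acts trivially on both $F/F^{(k)}$ and $F^{(k)}/F^{(k+1)}$. For $k\ge1$, such automorphisms commute on $F/F^{(k+1)}$. For $k=0$, they commute on $F/\gamma_3F$. This proves the claim.

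By the claim and $c+1$ applications of Lemma 2.2, such a noncommuting pair in $D_k$ yields a noncommuting pair in $D_{k+1}$, of bounded length in the old pair.

Replace $a,a'$ by bounded rotationless powers. They still do not commute. By (F3), there is a largest $k$ with $a,a'\in D_k$. Let $b$ be one of them that is not in $D_{k+1}$, and put $R=F^{(k+2)}\le M_{k+1}$. Three applications of the previous paragraph give noncommuting $w_1,w_2\in D_{k+3}$. All the words used have length bounded independently of $k$. Let $L_1$ be such a bound. ∎

## 5. A finiteness theorem for triangular automorphisms

This section is independent of the preceding ones. Let $\Phi$ be free on a possibly infinite set $\mathcal E$ of *letters*. The Magnus expansion $\mu(e)=1+X_e$ embeds $\Phi$ in the noncommutative power series in the $X_e$.

For $g\ne1$, let $\operatorname{ord}(g)$ be the lowest degree occurring in $\mu(g)-1$. It is invariant under automorphisms, and it is at least $m$ on $\gamma_m\Phi$. A letter $e$ *appears* in a term if that term involves $X_e$.

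A sequence $(g_j)_{j\ge0}$ in $\Phi$ is:

- *confined* if the reduced words $g_j$ together use only finitely many letters;
- *formally confined* if, for each $m$, only finitely many letters appear in the terms of degree at most $m$ of all the $\mu(g_j)$;
- *formally confined up to conjugacy* if conjugating its terms separately gives a formally confined sequence.

The first two properties are preserved by termwise products and inverses. All three are preserved by applying a fixed homomorphism of free groups.

**Lemma 5.1.** *In $\Phi*\langle t\rangle$, let*
$$g_j=t^{\epsilon_1}p_{1,j}\,t^{\epsilon_2}p_{2,j}\cdots t^{\epsilon_s}p_{s,j},$$
*where $s\geq1$, $\epsilon_i=\pm1$, $1\ne p_{i,j}\in\Phi$, and $d_i=\operatorname{ord}(p_{i,j})$ is independent of $j$. If $(g_j)$ is formally confined up to conjugacy, then each sequence $(p_{i,j})_j$ is formally confined.*

*Proof.* For each nonempty monomial $M$ in the $X_e$, $e\in\mathcal E$, introduce a commuting variable $[M]$ of degree $|M|$. Define a linear map $\mathrm{Tr}$ on power series as follows. It sends every cyclic permutation of $X_tM_1\cdots X_tM_s$ to $[M_1]\cdots[M_s]$, and it sends all other monomials to zero. The function $\mathrm{Tr}\circ\mu$ is invariant under conjugation.

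A contributing monomial contains $X_t$ exactly $s$ times, with no two occurrences cyclically adjacent. In the expansion of $g_j$, it must therefore take one $X_t$ from each $t^{\epsilon_i}$ and a nonempty monomial from each $p_{i,j}$. Hence
$$\mathrm{Tr}\,\mu(g_j)=\pm\, q_{1,j}\cdots q_{s,j},$$
where $q_{i,j}$ is obtained from $\mu(p_{i,j})-1$ by replacing each $M$ by $[M]$. By hypothesis, only finitely many letters appear in these products in any given degree.

Put $D=\sum d_i$. It suffices to prove the following: if $e$ appears in some $q_{i,j}$ in degree at most $m$, then $e$ appears in $q_{1,j}\cdots q_{s,j}$ in degree at most $D+sm$.

Write $q_{i,j}=L_i+N_i$, where $N_i$ consists of the terms in which $e$ appears. Let $\nu_i\geq d_i$ be the lowest degree of $N_i$, with $\nu_i=\infty$ if $N_i=0$. Put $\lambda=\min_i(\nu_i-d_i)$, so $0\le\lambda\le m$.

Consider $\prod_i(L_i+zN_i)$. Give the new variable $z$ weight $-\lambda$, and give each $[M]$ weight $|M|$. The $i$-th factor has lowest weight $d_i$. For at least one $i$, its part of lowest weight involves $z$. Polynomial rings are domains, so the part of weight $D$ in the product involves $z^a$ for some $1\le a\le s$.

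The coefficient of $z^a$ consists of those terms of $\prod_i q_{i,j}$ that have exactly $a$ factors $[M]$ involving $X_e$. It is nonzero in degree $D+a\lambda\le D+sm$, as required. ∎

**Lemma 5.2.** *Let $(v_j)$ be a confined sequence of nontrivial elements with $\operatorname{ord}(v_j)=d$ constant. If $(z_jv_jz_j^{-1})$ is formally confined, then so is $(z_j)$.*

*Proof.* Fix $m$, and put $y_j=z_jv_jz_j^{-1}$. All but finitely many letters $e$ occur in no $v_j$ and appear in no $\mu(y_j)$ in degree at most $m+d$. Suppose that such an $e$ appears in $\mu(z_j)$, first in degree $l\le m$.

Let $N\ne0$ be the sum of the terms of degree $l$ of $\mu(z_j)$ in which $e$ appears. Let $V\neq0$ be the degree $d$ part of $\mu(v_j)$, which is also that of $\mu(y_j)$. In the identity
$$\mu(z_j)(\mu(v_j)-1)=(\mu(y_j)-1)\mu(z_j),$$
compare the terms of degree $l+d$ in which $e$ appears. This gives $NV=VN$. But the earliest position of $X_e$ among the monomials of $VN$ is $d$ places later than among those of $NV$. This is a contradiction. ∎

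Now suppose that each letter has a *height* in $\{1,\dots,r\}$. Let $\Phi_i$ be generated by the letters of height at most $i$. An endomorphism $\alpha$ is *triangular* if
$$\alpha(e)=\sigma(e)u_e,$$
where $\sigma$ is a height-preserving permutation of $\mathcal E$, and $u_e\in\Phi_{i-1}$ when $e$ has height $i$. By induction on height, $\alpha$ is an automorphism preserving each $\Phi_i$. Compositions of triangular automorphisms are triangular.

Let $g\neq 1$ be a cyclically reduced word, and let $i$ be the greatest height of its letters. Call the letters of height $i$ *top letters*. Cut the cyclic word just before each top letter $e$ and just after each inverse $e^{-1}$ of a top letter, as in [BFH1, Lemma 4.1.4]. The resulting nonempty words are the *pieces* of $g$. They have the forms
$$\gamma,\qquad e\gamma,\qquad \gamma e^{-1},\qquad e\gamma e'^{-1},$$
with $\gamma\in\Phi_{i-1}$ and $e,e'$ top letters.

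**Lemma 5.3.** *Let $\beta_j$ be triangular automorphisms, with permutations $\sigma_j$. Suppose that $(\beta_jg)$ is formally confined up to conjugacy. Then $(\beta_jp)$ is formally confined for each piece $p$. Also $\{\sigma_j(e):j\geq0\}$ is finite for each top letter $e$ occurring in $g$.*

*Proof.* Add a new letter $t$, and a new letter $y_e$ for each letter $e$ of height $i$. Define a homomorphism $\theta$ by $\theta(e)=y_ete$ for letters of height $i$, fixing the other letters of $\mathcal E$. Extend $\beta_j$ by $t\mapsto t$ and $y_e\mapsto y_{\sigma_j(e)}$. Then $\theta\beta_j=\beta_j\theta$ on $\Phi_i$.

As a cyclic word, $\theta(g)=t^{\epsilon_1}p_1\cdots t^{\epsilon_s}p_s$. Each $p_l$ is either a piece with some letters $y_e^{\pm1}$ possibly attached at its ends, or a word $y_e^{-1}y_{e'}$ with $e\ne e'$. In particular $p_l\ne1$. By Lemma 5.1, each $(\beta_jp_l)_j$ is formally confined. Killing the $y_e$ proves the first assertion.

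Each top letter $e$ of $g$ occurs in some piece $p$. Unless $p=e\gamma e^{-1}$, the letter $\sigma_j(e)$ appears in $\mu(\beta_jp)$ in degree one. If $p=e\gamma e^{-1}$, it appears in degree $\operatorname{ord}(p)+1$. Indeed, the terms of that degree involving $X=X_{\sigma_j(e)}$ sum to $XV-VX\ne0$, where $V$ is the leading term of $\mu(\beta_jp)-1$. The second assertion follows. ∎

**Theorem 5.4.** *Let $\alpha$ be triangular, and let $g\in\Phi_i$.*

1. *If the orbit $(\alpha^jg)_{j\geq0}$ is formally confined, then it is confined.*
2. *If the orbit is formally confined up to conjugacy, then $g=zvz^{-1}$, where $z,v\in\Phi_i$ and the orbit of $v$ is confined.*

*Proof.* For a given $i$, (1) implies (2). Indeed, if $g\neq1$, some cyclic permutation $v$ of the cyclic reduction of $g$ is the product of its pieces. By Lemma 5.3, the orbit of $v$ is formally confined.

We prove (1) by induction on $i$, for all $\alpha$ at once. The case $i=0$ is trivial.

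Add an $\alpha$-fixed letter $e_0$ of height $i$, apply Lemma 5.3 to $e_0g$, and then kill $e_0$. This writes $g$ as a product of words of the four displayed forms, each with formally confined orbit. It also shows that the letters of height $i$ in $g$ are $\sigma$-periodic. An orbit is confined if the orbit under some positive power of $\alpha$ is confined. So we may assume that $\sigma$ fixes these letters. It remains to treat a single word $p$ of one of the four forms.

Put $\delta=p^{-1}\alpha(p)$. Its orbit is formally confined, and
$$\alpha^j(p)=p\,\delta\,\alpha(\delta)\cdots\alpha^{j-1}(\delta).$$
So the orbit of $p$ is confined whenever that of $\delta$ is.

If $p=\gamma$, apply the induction hypothesis to $p$. If $p=e\gamma$, apply it to $\delta=\gamma^{-1}u_e\alpha(\gamma)\in\Phi_{i-1}$. The case $p=\gamma e^{-1}$ follows by inversion.

Finally let $p=e\gamma e'^{-1}$. Then $\delta=e'\delta'e'^{-1}$ with $\delta'\in\Phi_{i-1}$, and we may assume $\delta'\ne1$. The orbit of $\delta'$ is formally confined up to conjugacy. By (2) for $i-1$, we have $\delta'=zvz^{-1}$, where $z\in\Phi_{i-1}$ and the orbit of $v$ is confined. Now
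$$\alpha^j(\delta)=\alpha^j(e'z)\;\alpha^j(v)\;\alpha^j(e'z)^{-1}.$$
By Lemma 5.2, the orbit of $e'z$ is formally confined. By the case $e\gamma$ already treated, it is confined. Hence the orbit of $\delta$ is confined. ∎

## 6. An invariant splitting

Fix $R=F^{(l)}$ with $l\ge2$, and put $P=F/R$. The group $P$ is residually torsion-free nilpotent [Gr], and in particular torsion-free.

Let $b$ be UPG, with representative $f:G\to G$ as in (F4). Let $\widehat G$ be the cover of $G$ corresponding to $R$. It is locally finite, with deck group $P$.

Let $\mathcal S$ be the set of $F$-conjugacy classes $[u]$, with $1\ne u\in R$, such that some finitely generated subgroup of $R$ meets every class $b^j[u]$, $j\ge0$. Equivalently, the circuits representing the classes $b^j[u]$ have closed lifts of uniformly bounded diameter in $\widehat G$.

**Proposition 6.1.** *Suppose that $w\in\mathrm{Out}(F)$ has a representative acting trivially on $F/[R,R]$, and that $b,wb$ is not a free pair. Then $w\mathcal S=\mathcal S$.*

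*Proof.* By Lemma 2.1, $K=\langle b^jwb^{-j}:j\in\mathbb Z\rangle$ is finitely generated. Lift its generators to automorphisms acting trivially on $F/[R,R]$. Let $K_0\le\mathrm{Aut}(F)$ be the group they generate. Choose $k_j\in K_0$ representing $b^jwb^{-j}$.

Let $[u]\in\mathcal S$. Choose a finitely generated $U\le R$ and elements $v_j\in U$ with $[v_j]=b^j[u]$. Then
$$b^jw[u]=[k_j(v_j)].$$

The group $K_0$ acts trivially on every quotient $\gamma_mR/\gamma_{m+1}R$. So its image $\overline K_0$ in $\mathrm{Aut}(R/\gamma_mR)$ is nilpotent, and so is $(R/\gamma_mR)\rtimes\overline K_0$. In this semidirect product, $\overline K_0$ and the image of $U$ generate a finitely generated nilpotent group. All its subgroups are finitely generated. Therefore, for every $m$, the elements $k_j(v_j)$ generate a finitely generated subgroup of $R/\gamma_mR$.

Let $\Phi$ be the free group on the edges of $\widehat G$, where lifts of $E_i$ have height $i$. Reading edge paths embeds $R=\pi_1\widehat G$ in $\Phi$. By the previous paragraph, $(k_j(v_j))$ is formally confined in $\Phi$.

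Let $g\in\Phi$ be a closed lift of the circuit representing $w[u]$, and let $e$ be a top letter occurring in $g$. Choose the lift of $f$ to $\widehat G$ that fixes the initial vertex of $e$. It permutes the vertices in each fibre. It thus induces a triangular automorphism $\alpha$ of $\Phi$ whose permutation fixes $e$.

The loop $\alpha^j(g)$ projects to the class $[k_j(v_j)]$. So there are deck transformations $\pi_j\in P$ such that $\pi_j\alpha^j(g)$ is conjugate to $k_j(v_j)$ in $\Phi$. Apply Lemma 5.3 to the triangular automorphisms $\pi_j\alpha^j$. It shows that $\{\pi_je\}$ is finite. Since $P$ acts freely on edges, $\{\pi_j\}$ is finite.

Hence $(\alpha^jg)$ is itself formally confined up to conjugacy. By Theorem 5.4(2), the cyclic reductions of the $\alpha^jg$ use only finitely many edges. So $w[u]\in\mathcal S$. The same argument, with the same group $K$, applies to $w^{-1}$. ∎

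**Proposition 6.2.** *Suppose in addition that $b$ is rotationless and has nontrivial image in $\mathrm{Out}(P)$. Then $F$ has a nontrivial minimal cocompact action on a simplicial tree $T$ such that:*

1. *each edge stabilizer is trivial or maximal cyclic;*
2. *an element $1\neq u\in R$ is elliptic if and only if $[u]\in\mathcal S$;*
3. *every $b$-fixed conjugacy class of $F$ is elliptic.*

*Proof.* Take $f$ to be a completely split train track map [FH, Theorem 4.28]. Write $f_\#$ for $f$ followed by tightening. A *Nielsen path* is a path fixed by $f_\#$. Since $b$ grows polynomially, $f$ has the form in (F4) and the following properties [FH, Definition 4.7, Lemmas 4.21 and 4.25].

- Every $f(E)$ is completely split, and every circuit has a completely split $f_\#$-iterate. A complete splitting is a decomposition into *terms* between which no cancellation occurs under iteration. Each term is an edge, an indivisible Nielsen path or an exceptional path.
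- A *linear* edge satisfies $f(E)=Ec_E^{d_E}$, where $d_E\ne0$ and $c_E$ is a root-free closed Nielsen path in lower edges.
- Every Nielsen path is a concatenation of fixed edges and indivisible Nielsen paths. The latter have the form $Ec_E^p\bar E$.
- An exceptional path has the form $Ec^p\bar E'$, where $c=c_E=c_{E'}$ and $d_E\ne d_{E'}$.

*Tame paths.* Call an edge path $\rho$ *tame* if the lifts to $\widehat G$ of the paths $f^j_\#(\rho)$, $j\geq0$, have uniformly bounded diameter. Otherwise call it *wild*. Nielsen paths are tame, and so are products and inverses of tame paths.

Let $\mathcal G$ be the subgroupoid of the fundamental groupoid of $G$ generated by the tame edges and by the loops $Ec_E\bar E$ for wild linear edges $E$. All its elements are tame. By induction on height, it contains every Nielsen path.

The $j$-th iterate of an exceptional path is $Ec^{p+j(d_E-d_{E'})}\bar E'$. Since $P$ is torsion-free, the path can be tame only if $c\in R$. In that case $E$ and $E'$ are tame. Thus **every tame term of a complete splitting lies in $\mathcal G$.**

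*The tree.* Form a graph $Y$ from $G$ by deleting the interiors of the wild edges, and attaching a loop $\ell_E$ at the initial vertex of each wild linear edge $E$. Map $Y$ to $G$ by sending $\ell_E$ to $Ec_E\bar E$. Each $c_E$ is the image of a loop $c'_E$ in $Y$ that uses only tame edges and loops $\ell_{E'}$ with $E'$ lower than $E$.

Put the wild edges back. For each wild linear edge, attach a 2-cell identifying $\ell_E$ with $Ec'_E\bar E$. The resulting complex collapses to $G$, by eliminating the $\ell_E$ from the top down.

This complex is also a graph of spaces. Its vertex spaces are the components of $Y$. They are joined by an arc for each wild nonlinear edge and by an annulus for each wild linear edge. The annuli are $\pi_1$-injective, because $c_E\neq1$ in $F$. The Bass–Serre tree $T$ satisfies (1). Its vertex stabilizers are the conjugates of the finitely generated groups $V_v$ of loops of $\mathcal G$ based at vertices $v$.

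*Elliptic elements.* If $E$ is tame, then all terms of $f(E)$ are tame. Hence $f_\#(\mathcal G)\subset\mathcal G$. So the automorphism $B_v$ that $f$ induces on $\pi_1(G,v)$ maps $V_v$ into itself. An automorphism of $F$ that maps a finitely generated subgroup into itself maps it onto itself [BFH1, Lemma 6.0.6]. Therefore $[u]$ is elliptic if and only if $b[u]$ is.

Suppose that $[u]\in\mathcal S$, or that $b[u]=[u]$. Some iterate of its circuit is completely split, and all the terms are tame. That iterate is elliptic, so $u$ is elliptic. Conversely, a nontrivial elliptic element of $R$ is represented by a tame loop, so its class lies in $\mathcal S$. This proves (2) and (3).

*Nontriviality.* Suppose that $V_v=F$ for some $v$. Then every loop at $v$ is tame, so every element of $P$ has finite $B_v$-orbit. As $P$ is finitely generated, $B_v$ has finite order on $P$.

The automorphism $B_v$ is unipotent on $H_1(F)$. Hence it is unipotent on the rational Lie algebra of each quotient $(P/\gamma_mP)/\text{torsion}$. Having finite order, it is trivial on these quotients, and therefore on $P$. This contradicts the hypothesis on $b$. So the action is nontrivial, and we pass to its minimal subtree. ∎

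A noncyclic subgroup of $F$ whose elements are all elliptic fixes a unique vertex of $T$. Indeed, by Serre's lemma each of its finitely generated noncyclic subgroups fixes a vertex. That vertex is unique by (1), so it is the same for all of them.

Let $\mathcal V$ be the set of noncyclic vertex stabilizers of $T$. These are the maximal noncyclic elliptic subgroups.

**Corollary 6.3.** *Under the hypotheses of Propositions 6.1 and 6.2, every representative $W$ of $w$ preserves $\mathcal V$.*

*Proof.* For $V\in\mathcal V$, the subgroup $V\cap R$ contains $V^{(l)}$ and so is noncyclic. By the two propositions, all elements of $W(V\cap R)$ are elliptic. This group therefore fixes a unique vertex. The group $W(V)$ normalizes it, and so fixes the same vertex. The same holds for $W^{-1}$, so $W$ preserves the maximal noncyclic elliptic subgroups. ∎

## 7. Proof of Theorem A

For $H\le\mathrm{Out}(F)$, let $\nu(H)$ be the dimension of the subspace of $H_1(F;\mathbb Q)$ spanned by the conjugacy classes that $H$ fixes. Let $\mathsf P(n,d)$ be Theorem A in rank $n$, restricted to sets $S$ with $\nu(\langle S\rangle)\ge d$.

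The theorem is trivial in rank one, and $\mathsf P(n,n+1)$ is vacuous. We prove $\mathsf P(n,d)$, assuming $\mathsf P(n,d+1)$ and the theorem in smaller ranks.

Let $H=\langle S\rangle$ be not virtually abelian, with $\nu(H)\ge d$. Call an element *short* if its $S$-length is bounded in terms of $n$. The procedure below has a bounded number of steps, and each step uses words of bounded length in elements already constructed. So all the elements involved are short. We stop as soon as a free pair appears.

### Initial step

The subgroup $H\cap\Gamma$ is generated by words of length at most $2[\mathrm{Out}(F):\Gamma]-1$. It is nonabelian, so two of these words do not commute. Let $H_0$ be the group they generate. By Lemma 2.2, applied twice, $H_0^{(2)}$ contains a short noncommuting pair.

All later elements lie in $H_0^{(2)}$. If one of the short words examined below is exponentially growing, Proposition 3.1 gives a short free pair. So we may assume that they are all polynomially growing.

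### One round

The input is a short noncommuting pair $a,a'\in H_0^{(2)}$ that is trivial on a free factor system $\mathcal F_0$ whose factors are noncyclic. In the first round, $\mathcal F_0$ is empty.

Apply Proposition 4.3 to obtain $b,w_1,w_2$ and $R$. If $b,w_ib$ is a free pair for some $i$, we are done. Otherwise take $T$ and $\mathcal V$ from §6. By Corollary 6.3, $w_1$ and $w_2$ preserve $\mathcal V$. By (F2), we may replace $w_1,w_2$ by bounded powers at any point without making them commute. Write $H_1=\langle w_1,w_2\rangle$.

**Case 1: all edge stabilizers of $T$ are nontrivial.** We show that there is a short free pair.

We first pass to the tree of cylinders [GL], which has a simple description here. Let $C$ be an edge stabilizer. Since $C$ is maximal cyclic and self-normalizing, its fixed subtree is finite. If a vertex of this subtree has cyclic stabilizer, then all its incident edges lie in the subtree. Since $T$ has no leaves, the subtree has at least two vertices with noncyclic stabilizer.

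Replace each such subtree by the cone on its vertices with noncyclic stabilizer. The result is a bipartite tree $T_c$ with the same elliptic elements as $T$. Its vertices are the members of $\mathcal V$ and the nontrivial intersections of two distinct members. Adjacency is inclusion. Hence $T_c$ is $H_1$-invariant. It is cocompact and has no leaves, so it is minimal.

The graph $F\backslash T_c$ has first Betti number at most $n$. By Euler characteristic, it has at most $n-1$ vertices with noncyclic group. Its other vertices have valence at least two. So it has at most $4n-4$ edges.

After passing to bounded powers, $H_1$ preserves each orbit of edges. Collapse all orbits but one. We obtain an $H_1$-invariant one-edge splitting over a maximal cyclic group $\langle c\rangle$. After squaring $w_1,w_2$, every element of $H_1$ has a representative that fixes $c$ and the corresponding oriented edge.

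Restrict these representatives to the vertex groups. This gives a homomorphism from $H_1$ to the product of their outer automorphism groups. Edge groups are their own centralizers, so the kernel consists of powers of the Dehn twist about $c$. Since $H_1$ is not virtually solvable, its image in $\mathrm{Out}(V)$ is not virtually abelian for some vertex group $V$.

Suppose that the splitting is an amalgam. Both vertex groups are noncyclic, and their ranks sum to $n+1$. So $V$ has rank less than $n$. Induction on rank gives a short free pair.

Suppose instead that $F=\langle V,t\mid t^{-1}ct=c'\rangle$. Then $V$ has rank $n$. The chosen representatives fix $c$ and send $t$ into $tV$. So they fix the $V$-conjugacy classes of $c$ and $c'$.

Every $H$-fixed conjugacy class is fixed by $b$. By Proposition 6.2(3), it has a representative $u\in V$. Either $u$ is $V$-conjugate to a power of $c$ or $c'$, or it fixes only one vertex of the Bass–Serre tree. In the second case, every conjugate of $u$ lying in $V$ is $V$-conjugate to $u$. In both cases, $H_1$ fixes the $V$-conjugacy class of $u$.

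The map $H_1(V;\mathbb Q)\to H_1(F;\mathbb Q)$ is not onto, and both spaces have dimension $n$. So its kernel, which is spanned by $[c]-[c']$, is nonzero. The span of the classes of $V$ fixed by $H_1$ contains this kernel, and its image has dimension at least $d$. Thus the image of $H_1$ in $\mathrm{Out}(V)$ has $\nu\ge d+1$. Now $\mathsf P(n,d+1)$ gives a short free pair.

**Case 2: some edge stabilizer of $T$ is trivial.** Let $\mathcal F$ be the smallest free factor system carrying $\mathcal V$. It is proper, because $T$ collapses to a nontrivial free splitting. Its factors are noncyclic by minimality. It is $H_1$-invariant, and by (F2), $H_1$ fixes the conjugacy class of each factor.

By Proposition 6.2(3), every noncyclic subgroup fixed pointwise by a representative of $b$ is elliptic in $T$, and so is carried by $\mathcal F$. Since $b$ is trivial on $\mathcal F_0$, the system $\mathcal F$ carries $\mathcal F_0$. By Lemma 2.4, $b$ is not trivial on $\mathcal F$. So $\mathcal F$ is strictly larger than $\mathcal F_0$.

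If the image of $H_1$ in $\mathrm{Out}(A)$ is not virtually abelian for some factor $A$ of $\mathcal F$, induction on rank gives a short free pair.

Otherwise, pass to bounded powers of $w_1,w_2$ that act trivially on $H_1(A;\mathbb Z/3)$ for each factor $A$. By (F2), their restrictions to each $A$ commute. Lemma 2.2 now gives a short noncommuting pair that is trivial on $\mathcal F$. Start a new round with this pair, and with $\mathcal F$ in place of $\mathcal F_0$.

### Termination

Each round either produces a short free pair or strictly enlarges $\mathcal F_0$. A strictly increasing chain of free factor systems of $F_n$ has at most $2n$ members. So a short free pair appears within $2n$ rounds. This proves $\mathsf P(n,d)$, and $\mathsf P(n,0)$ is Theorem A. ∎

## References

[AAS] J. W. Anderson, J. Aramayona, K. J. Shackleton, *Uniformly exponential growth and mapping class groups of surfaces*, arXiv:math/0508321.

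[AH] *An acylindrically hyperbolic group of non-uniform exponential growth*, arXiv:2606.15945.

[ANS] C. Abbott, T. Ng, D. Spriano, *Hierarchically hyperbolic groups and uniform exponential growth*, Math. Z. 306 (2024).

[Be] E. A. Bering IV, *Uniform independence for Dehn twist automorphisms of a free group*, Proc. London Math. Soc. 118 (2019).

[BeF] M. Bestvina, M. Feighn, *Subfactor projections*, J. Topol. 7 (2014).

[BFH1] M. Bestvina, M. Feighn, M. Handel, *The Tits alternative for Out(Fₙ) I*, Ann. of Math. 151 (2000).

[BFH2] M. Bestvina, M. Feighn, M. Handel, *The Tits alternative for Out(Fₙ) II*, Ann. of Math. 161 (2005).

[BFH3] M. Bestvina, M. Feighn, M. Handel, *Solvable subgroups of Out(Fₙ) are virtually abelian*, Geom. Dedicata 104 (2004).

[BL] H. Bass, A. Lubotzky, *Linear-central filtrations on groups*, Contemp. Math. 169 (1994).

[Br] E. Breuillard, *A strong Tits alternative*, arXiv:0804.1395.

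[BrF] E. Breuillard, K. Fujiwara, *On the joint spectral radius for isometries of non-positively curved spaces and uniform growth*, Ann. Inst. Fourier 71 (2021).

[CP] M. Clay, A. Pettet, *Twisting out fully irreducible automorphisms*, Geom. Funct. Anal. 20 (2010).

[CV] M. Culler, K. Vogtmann, *Moduli of graphs and automorphisms of free groups*, Invent. Math. 84 (1986).

[EMO] A. Eskin, S. Mozes, H. Oh, *On uniform exponential growth for linear groups*, Invent. Math. 160 (2005).

[FH] M. Feighn, M. Handel, *The recognition theorem for Out(Fₙ)*, Groups Geom. Dyn. 5 (2011).

[Fu] K. Fujiwara, *Subgroups generated by two pseudo-Anosov elements in a mapping class group. II. Uniform bound on exponents*, arXiv:0908.0995.

[GL] V. Guirardel, G. Levitt, *Trees of cylinders and canonical splittings*, Geom. Topol. 15 (2011).

[Gr] K. W. Gruenberg, *Residual properties of infinite soluble groups*, Proc. London Math. Soc. 7 (1957).

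[Gu] Y. Guerch, *Roots of outer automorphisms of free groups and centralizers of abelian subgroups of Out(F_N)*, arXiv:2212.07674.

[HM1] M. Handel, L. Mosher, *Subgroup decomposition in Out(Fₙ)*, Mem. Amer. Math. Soc. 264 (2020).

[HM2] M. Handel, L. Mosher, *The free splitting complex of a free group I: Hyperbolicity*, Geom. Topol. 17 (2013).

[HM3] M. Handel, L. Mosher, *The free splitting complex of a free group II: Loxodromic outer automorphisms*, Trans. Amer. Math. Soc. 372 (2019).

[HM4] M. Handel, L. Mosher, *Relative free splitting and free factor complexes: An overview*, arXiv:2607.19249. Theorem A is stated there and proved in Parts II and III of that series.

[KLN] R. Kropholler, R. A. Lyman, T. Ng, *Extensions of hyperbolic groups have locally uniform exponential growth*, arXiv:2012.14880.

[Ma] J. Mangahas, *Uniform uniform exponential growth of subgroups of the mapping class group*, Geom. Funct. Anal. 19 (2010).

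[Mi] J. Milnor, *Growth of finitely generated solvable groups*, J. Differential Geom. 2 (1968).

[Mo] H. Y. Mochizuki, *Unipotent matrix groups over division rings*, Canad. Math. Bull. 21 (1978).

[Ng] T. Ng, *Efficient free subgroups of extensions*, talk slides, Young Geometric Group Theory X.

[Ze] E. I. Zelmanov, *Engel Lie algebras*, Siberian Math. J. 29 (1988).
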